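\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\im}{Im}

\title{Nash Equilibrium Points for Non-Markovian Nonzero-sum Stochastic
Differential Games with Unbounded Coefficients}
\author{Claude}
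\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonzero-sum stochastic differential game with controlled drift
has a Nash equilibrium point under the generalized Isaacs condition, without
Markov structure or ellipticity. The coefficients may be unbounded, and the
continuity required in that condition can be relaxed to a convexity property.
Counterexamples show that it cannot be deleted, even if mixed controls are
allowed. The proof rests on a compactness theorem for sets of adapted processes
which are stable under pasting. This theorem also shows that every
multidimensional backward SDE with a continuous generator of linear growth has
a strong solution.
\end{abstract}

\section{Introduction}

We study a game in which $N$ players act on the drift of a system. When they
use the controls $u=(u^1,\dots,u^N)$, the state follows, in the weak
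formulation,
\begin{equation}\label{state}
dX_t=\big(\mu_t+\sigma_tb(t,u_t)\big)dt+\sigma_tdB^u_t ,
\end{equation}
and player $i$ pays $J_i(u)=\E^u[g^i+\int_0^Th_i(t,u_t)dt]$. All the data may
depend on the past. A Nash equilibrium point (NEP) is a control $u^*$ from
which no player can lower his cost by deviating alone.

Hamad\`ene, Lepeltier and Peng \cite{HLP} obtained a NEP from an
$N$-dimensional backward SDE (BSDE) whose generator is continuous but not
Lipschitz. Hamad\`ene and Mu \cite[Theorem 4.2]{HM} extended this result from
bounded drifts to drifts of linear growth. They assume that the data are
Markovian and that $\sigma$ is Lipschitz, bounded and boundedly invertible.
They also assume the generalized Isaacs condition, which has two parts:
(i) the static games defined by the Hamiltonians have a measurable selection of
equilibria; (ii) the resulting values are continuous in the gradient variable.
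Their method relies on a domination property of the laws of the state. It has
since been carried to risk-sensitive costs \cite{HMrisk}, bang-bang controls
\cite{HMbang} and infinite horizon \cite{HSW}, always for Markovian data.
Analytic methods are used in \cite{BG,Man}.

Less is known without the Markov property. BSDEs with continuous generators have
been solved in dimension one \cite{LSM}, under uniform continuity and structural
conditions \cite{Ham}, for discrete functionals of a diffusion \cite{HuMa}, and
for generic generators \cite{BMO}. Solutions on an enlarged space are studied in
\cite{BRF}. Qiao and Zhang \cite{QZ} describe the limits of values of approximate
equilibria through path-dependent BSDEs. Recently Wang \cite{Wang} solved an
explicit family of $2\times2$ quadratic systems, driven by one Brownian motion,
for all bounded terminal values. His proof iterates sets of attainable initial
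values up to a fixed family, and uses the special form of those systems.

The present paper contains three results.
\begin{enumerate}
\item A multidimensional BSDE with a continuous generator of linear growth and
$L^p$ data, $p>1$, has a solution in the Brownian filtration
(Theorem \ref{peano}). To our knowledge this was open.
\item The theorem of \cite{HM} holds for arbitrary adapted data, with no
regularity or ellipticity of $\sigma$ and with a weaker form of (ii)
(Theorem \ref{main}). For coefficients continuous in compact actions, no Isaacs
condition is needed if the players can use a public random signal
(Corollary \ref{public}).
\item The theorem of \cite{HM} becomes false if (ii) is deleted, already for two
players, $\sigma=1$ and bounded continuous coefficients. With four players, such
a game may have no NEP even in mixed controls (Theorem \ref{counter}). In the
nonexistence results of \cite{FdR,Wang} the actions are unbounded; ours are
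compact.
\end{enumerate}

Section 2 gives the assumptions and compares them with those of \cite{HM}.
Section 3 relates equilibria to BSDEs. In Section 4 we prove the compactness
theorem and the existence results. As usual we approximate the generator by
Lipschitz ones, but we let the index of the approximation be an adapted process.
The approximate solutions can then be pasted at stopping times, and this
property alone produces a strongly convergent sequence. Section 5 contains the
counterexamples.

\section{Setting of the problem}

Let $T>0$ and let $B$ be an $m$-dimensional Brownian motion on
$(\Omega,\cF,\PP)$, with augmented filtration $(\cF_t)_{t\le T}$ and $\cF=\cF_T$.
We write $\cP$ for the progressive $\sigma$-field. A function of $(t,\omega,e)$
is called measurable if it is $\cP\otimes$Borel measurable, and $\omega$ is
usually omitted. The space $\mathcal S^p$ consists of the continuous adapted $Y$
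with $\E\sup_t|Y_t|^p<\infty$, and $\mathcal H^p$ of the $\cP$-measurable $Z$
with $\E(\int_0^T|Z_t|^2dt)^{p/2}<\infty$. Constants $C$ may change from line to
line.

Player $i$ has a separable metric space $U_i$ of actions, and his controls are
the $\cP$-measurable $U_i$-valued processes. Put $U=\prod_iU_i$. The data are
measurable functions $b(t,u)\in\R^m$ and $h_i(t,u)\in\R$, and a random vector
$g=(g^1,\dots,g^N)$. For a process $\theta$, let
\[
\zeta(\theta)=\exp\Big(\int_0^T\theta_tdB_t-\frac12\int_0^T|\theta_t|^2dt\Big),
\qquad d\PP^\theta=\zeta(\theta)d\PP .
\]

\noindent\textbf{Assumption (H1).} There are $p>1$ and $\cP$-measurable processes
$\alpha,\beta$ with values in $[0,\infty)$ such that $|h_i(t,u)|\le\alpha_t$,
$|b(t,u)|\le\beta_t$ and $\int_0^T\beta_t^2dt<\infty$ a.s. Moreover, if $\Theta$
is the set of $\cP$-measurable $\theta$ with $|\theta|\le\beta$, then
$\PP^\theta$ is a probability for each $\theta\in\Theta$, and
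\[
\sup_{\theta\in\Theta}\E^\theta[G^p]<\infty,\qquad
\text{where } G:=|g|+\int_0^T\alpha_tdt .
\]

For a control $u$, let $\PP^u$ be $\PP^\theta$ with $\theta_t=b(t,u_t)$. Then
$B^u=B-\int_0^\cdot b(t,u_t)dt$ is a $\PP^u$-Brownian motion. The costs are
\[
J_i(u)=\E^u\Big[g^i+\int_0^Th_i(t,u_t)dt\Big].
\]
We write $[u^{-i}|v]$ for $u$ with its $i$-th entry replaced by $v$. A control
$u$ is a NEP if $J_i(u)\le J_i([u^{-i}|v])$ for every $i$ and every control $v$
of player $i$.

\begin{lemma}\label{growth}
Let $X_t=x_0+\int_0^t\mu_sds+\int_0^t\sigma_sdB_s$ with $\mu,\sigma$
$\cP$-measurable, and put $X^*_t=\sup_{s\le t}|X_s|$. Suppose that
$|h_i|\le\alpha$, $|b|\le\beta$ and, for some $C,\gamma\geq0$,
\[
|\mu_t|+|\sigma_t|(1+\beta_t)\le C(1+X_t^*),\quad
\alpha_t+\beta_t\le C(1+X_t^*)^\gamma,\quad |g|\le C(1+X_T^*)^\gamma .
\]
Then (H1) holds for every $p>1$, and $X$ satisfies \eqref{state} under $\PP^u$.
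\end{lemma}

\begin{proof}
Let $\theta\in\Theta$, $n>|x_0|$ and $\rho_n=\inf\{t:X_t^*\ge n\}\wedge T$. The
process $\theta^n=\theta1_{[0,\rho_n]}$ is bounded. Under $\PP^{\theta^n}$ and up
to $\rho_n$, the drift and volatility of $X$ are at most $C(1+X^*)$. The
Burkholder--Davis--Gundy and Gronwall inequalities give
$\E^{\theta^n}(X^*_{\rho_n})^q\le C_q$ for $q\ge2$, uniformly in $n$ and
$\theta$. Hence
\[
\E[\zeta(\theta)1_{\{\rho_n=T\}}]\ge1-C_2n^{-2},\qquad
\E[\zeta(\theta)(X_T^*)^q1_{\{\rho_n=T\}}]\le C_q .
\]
Letting $n\to\infty$ gives (H1). Equation \eqref{state} follows from the
definition of $B^u$.
\end{proof}

For $z=(z^1,\dots,z^N)\in(\R^m)^N$ the Hamiltonians are
\[
H_i(t,z,u)=z^i\cdot b(t,u)+h_i(t,u),\qquad H=(H_1,\dots,H_N).
\]
Let $\cN(t,z)$ be the set of static equilibria, that is, of $u\in U$ such that
$H_i(t,z,u)\le H_i(t,z,[u^{-i}|v])$ for all $i$ and $v\in U_i$. For a function
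$F(t,e)\in\R^N$ of a Euclidean variable $e$, we use the regularization from the
theory of discontinuous differential equations \cite{Fil},
\[
K[F](t,e)=\bigcap_{\varepsilon>0}\overline{\conv}\,
\{F(t,e'):|e'-e|\le\varepsilon\}.
\]
This set contains $F(t,e)$, and reduces to that point if $F(t,\cdot)$ is
continuous at $e$.

\medskip
\noindent\textbf{Assumption (H2): relaxed Isaacs condition.} There are measurable
maps $H^*(t,z)\in\R^N$ and $u^*(t,z,\eta)\in U$ such that, for all
$(t,\omega,z)$ and all $\eta\in K[H^*](t,z)$,
\[
u^*(t,z,\eta)\in\cN(t,z)\quad\text{and}\quad H(t,z,u^*(t,z,\eta))=\eta .
\]

\begin{remark}\label{compare}
Assumptions (A1)--(A3) of \cite{HM} imply (H1) and (H2). Indeed, Lemma
\ref{growth} applies with $\mu=0$, $b=\sigma^{-1}f$ and $\beta=C(1+|X|)$, where
$f$ is their controlled drift. Their Isaacs condition (A3) provides a measurable
$u^*(t,z)\in\cN(t,z)$ such that $H^*(t,z)=H(t,z,u^*(t,z))$ is continuous in $z$,
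and then $K[H^*]=\{H^*\}$.
\end{remark}

When the $U_i$ are compact, the game \emph{in mixed controls} is obtained by
replacing $U_i$ with the compact space $\Pr(U_i)$ of its probability measures,
and integrating $b$ and $h_i$ against the product measure. This preserves (H1).

We shall use the following selection theorem \cite[Theorem 18.19]{AB}. If a real
function is measurable in one variable and continuous in a second one, which
ranges over a compact metric space, then it has a minimizer in the second
variable that is measurable in the first.

\section{The game and its associated BSDE}

We begin with a bound on conditional costs which is uniform in the controls.

\begin{lemma}\label{envelope}
Under (H1) there is a continuous adapted process $R$ such that, for each
$\theta\in\Theta$, a.s.\ $\E^\theta[G|\cF_t]\le R_t$ for all $t\le T$.
\end{lemma}

\begin{proof}
Put $S_t=\operatorname{ess\,sup}_{\theta\in\Theta}\E^\theta[G|\cF_t]$. This family
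is directed upwards, since two elements of $\Theta$ can be pasted after $t$ along
an event of $\cF_t$. So for $s\le t$,
\[
\E[S_t|\cF_s]=\operatorname*{ess\,sup}_{\theta\in\Theta}
\E^{\theta1_{(t,T]}}[G|\cF_s]\le S_s ,
\]
and $S_0<\infty$. Set $S_t=G$ for $t\ge T$. The right limits of $S$ along the
rationals form a nonnegative c\`adl\`ag supermartingale, which dominates each
continuous process $\E^\theta[G|\cF_\cdot]$. Let $R-A$ be its Doob--Meyer
decomposition, with $A\ge0$. The local martingale $R$ is continuous because the
filtration is Brownian.
\end{proof}

The next statement is the usual verification argument and its converse; compare
\cite{HLP,HM,QZ}.

\begin{proposition}\label{verif}
Assume (H1). Let $u$ be a control, $Y$ a continuous adapted process and $Z$ a
$\cP$-measurable process with $\int_0^T|Z_t|^2dt<\infty$ a.s. Suppose that
\begin{equation}\label{linear}
Y_t=g+\int_t^TH(s,Z_s,u_s)ds-\int_t^TZ_sdB_s,\qquad t\le T,
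\end{equation}
and that $\sup_\tau\E^\theta|Y_\tau|^p<\infty$ for each $\theta\in\Theta$, where
$\tau$ runs over the stopping times.
\begin{enumerate}
\item[(i)] If $u_t\in\cN(t,Z_t)$, $dt\otimes d\PP$-a.e., then $u$ is a NEP.
\item[(ii)] The converse holds if, for every $i$, $U_i$ is compact and $b,h_i$
are continuous in $u^i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u'=[u^{-i}|v]$ and $\delta_t=H_i(t,Z_t,u'_t)-H_i(t,Z_t,u_t)$. Then
\[
dY^i_t+h_i(t,u'_t)dt=\delta_tdt+Z^i_tdB^{u'}_t .
\]
Suppose that $\delta$ has a constant sign. Localize the stochastic integral and
take expectations under $\PP^{u'}$. By uniform integrability of $(Y_\tau)$ and
monotone convergence,
\[
J_i(u')-Y_0^i=\E^{u'}\int_0^T\delta_tdt .
\]
In particular $J_i(u)=Y_0^i$. In case (i), $\delta\ge0$ for every $v$, which
proves the claim. For (ii), let $v_t$ be a measurable minimizer of
$H_i(t,Z_t,[u_t^{-i}|\cdot])$. Then $\delta\le0$ while $J_i(u')\ge J_i(u)$, so
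$\delta=0$ a.e.
\end{proof}

\section{Existence of solutions for non-Markovian BSDEs}

\subsection{A compactness theorem}

Let $I$ be a countable totally ordered set, $(\cG_q)_{q\in I}$ an increasing
family of sub-$\sigma$-fields of $\cF$, and $(c_q)_{q\in I}$ nonnegative
constants. The sets
\[
E_q=\{x\in L^2(\cG_q;\R^N):|x|\le c_q\text{ a.s.}\}
\]
are complete and separable for the $L^2$ norm. For $J\subset I$ we give
$E_J=\prod_{q\in J}E_q$ the product of the norm topologies.

\begin{definition}
A set $C\subset E_J$ is \emph{stable} if for all $x,x'\in C$, $q\in J$ and
$A\in\cG_q$ there is $x''\in C$ such that
\[
x''_r=1_Ax_r+1_{A^c}x'_r\qquad\text{for all }r\in J,\ r\ge q .
\]
\end{definition}

Nothing is required of the coordinates $r<q$. Stability is preserved by
restriction to a subset of $J$. By induction it allows pasting along any finite
$\cG_q$-measurable partition.

\begin{theorem}\label{compact}
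Let $A_1\supset A_2\supset\cdots$ be nonempty stable subsets of $E_I$. Then there
are $x^k\in A_k$ such that $(x^k_q)_{k\geq1}$ converges in $L^2$ for every
$q\in I$.
\end{theorem}

We first treat finitely many coordinates, using the random subsequence lemma
\cite{KS}: if $\xi_k$ are $\cG$-measurable random vectors with
$\sup_k|\xi_k|<\infty$ a.s., there are $\cG$-measurable positive integers
$\nu_1<\nu_2<\cdots$ such that $\xi_{\nu_k}$ converges a.s.

\begin{lemma}\label{finite}
Let $J$ be finite and let $C_1\supset C_2\supset\cdots$ be nonempty stable subsets
of $E_J$. Then $C=\bigcap_k\overline{C_k}$ is nonempty and stable. In particular,
the closure of a stable subset of $E_J$ is stable.
\end{lemma}

\begin{proof}
Write $J=\{1,\dots,n\}$. The set $C$ consists of the limits of sequences
$x^k\in C_k$. We make the following claim.

\emph{If $x^k\in C_k$ and $x^k_r\to x_r$ for all $r>j$, there are
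$\tilde x^k\in C_k$ such that $\tilde x^k_r\to x_r$ for all $r>j$ and
$\tilde x^k_j$ converges.}

Since the $C_k$ decrease, we may pass to a subsequence and assume that
$x^k_r\to x_r$ a.s.\ for $r>j$. Choose $\cG_j$-measurable $\nu_1<\nu_2<\cdots$
such that $x_j^{\nu_k}$ converges a.s. We still have $x_r^{\nu_k}\to x_r$ a.s.\
for $r>j$. Take integers $l_k\ge k$ with $\PP(\nu_k>l_k)\le1/k$. The index
$\nu_k\wedge l_k$ takes its values in $\{k,\dots,l_k\}$, and $x^k,\dots,x^{l_k}$
all belong to $C_k$. By stability there is $\tilde x^k\in C_k$ with
$\tilde x^k_r=x_r^{\nu_k\wedge l_k}$ for $r\ge j$. These coordinates are bounded
and converge in probability, hence in $L^2$. This proves the claim.

Starting from arbitrary $x^k\in C_k$ and applying the claim for $j=n,\dots,1$, we
find a point of $C$. Now let $x,x'\in C$, $q\in J$ and $A\in\cG_q$. Approximate
$x$ and $x'$ by elements of $C_k$, and paste these along $A$ inside $C_k$. The
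coordinates $r\ge q$ of the resulting sequence converge to
$1_Ax_r+1_{A^c}x'_r$. The claim for $j=q-1,\dots,1$ gives a point of $C$ with
these coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Let $J_1\subset J_2\subset\cdots$ be finite sets with union $I$. Let $\pi_n$
denote restriction to $J_n$, and put
$d_n(x,x')=\max_{q\in J_n}\|x_q-x'_q\|_{L^2}$. Call \emph{tower} a sequence of
nonempty closed stable sets $C_n\subset E_{J_n}$ with $\pi_nC_{n+1}\subset C_n$.
By Lemma \ref{finite}, the sets
\[
C_n^0=\bigcap_k\overline{\pi_nA_k}
\]
form a tower.

Order the towers by termwise inclusion. The termwise intersection of a chain of
towers is a tower. Indeed, fix $n$. Since $E_{J_n}$ is separable, the
intersection of a chain of closed sets is the intersection of a countable
subfamily, and therefore of a decreasing sequence from the chain. It is nonempty
and stable by Lemma \ref{finite}. Zorn's lemma now gives a minimal tower $(C_n)$
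contained in $(C_n^0)$.

The sets $\overline{\pi_nC_{n+1}}$ form a tower contained in $(C_n)$. By
minimality, $\pi_nC_{n+1}$ is dense in $C_n$ for every $n$. We conclude as in the
Mittag-Leffler theorem on inverse limits \cite{Bou}. Choose successively
$y^n\in C_n$ with $d_n(y^{n+1},y^n)\le2^{-n}$. Each coordinate of $(y^n)$ is then
a Cauchy sequence. Since $y^n\in\overline{\pi_nA_n}$, there is $x^n\in A_n$ with
$d_n(x^n,y^n)\le2^{-n}$, and $(x^n)$ is the required sequence.
\end{proof}

\subsection{Convergence of the approximating scheme}

Let $\xi\in L^p(\cF_T;\R^N)$ with $p>1$, and let $F(t,y,z)\in\R^N$ be measurable.
In this subsection $\alpha,\beta$ are any nonnegative $\cP$-measurable processes
such that
\begin{equation}\label{lin}
|F(t,y,z)|\le\alpha_t+\beta_t(|y|+|z|),\qquad
\int_0^T(\alpha_t+\beta_t^2)dt<\infty\ \text{ a.s.}
\end{equation}
Write $e=(y,z)$. Let $\varrho$ be a smooth probability density supported in the
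unit ball. Let $\chi$ be smooth, compactly supported, $[0,1]$-valued and equal to
$1$ on that ball. For $k\ge1$ put
\[
F^k(t,e)=1_{\{\alpha_t+\beta_t\le k\}}\,\chi(e/k)
\int F\Big(t,e+\frac{e'}{2k(1+\beta_t)}\Big)\varrho(e')de' .
\]
Then $F^k$ is bounded and Lipschitz in $e$, with deterministic constants
depending on $k$, and
\[
|F^k(t,y,z)|\le1+\alpha_t+\beta_t(|y|+|z|).
\]

Let $\cK_k$ be the set of bounded $\cP$-measurable processes $\kappa$ with values
in $\{k,k+1,\dots\}$. For $\kappa\in\cK_1$ the generator $F^{\kappa_t}(t,e)$ is
again bounded and uniformly Lipschitz. By \cite{BDHPS}, there is a unique
$(Y^\kappa,Z^\kappa)\in\mathcal S^p\times\mathcal H^p$ such that
\begin{equation}\label{approx}
Y_t^\kappa=\xi+\int_t^T\eta^\kappa_sds-\int_t^TZ^\kappa_sdB_s,\qquad
\eta_t^\kappa=F^{\kappa_t}(t,Y_t^\kappa,Z_t^\kappa).
\end{equation}

\begin{proposition}\label{scheme}
Suppose that there is a continuous adapted process $R$ with $|Y^\kappa|\le R$ for
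all $\kappa\in\cK_1$. Then there are a continuous adapted $Y$ and
$\cP$-measurable $Z,\eta$, with $\int_0^T(|Z_t|^2+|\eta_t|)dt<\infty$ a.s., such
that
\begin{equation}\label{incl}
Y_t=\xi+\int_t^T\eta_sds-\int_t^TZ_sdB_s,\qquad
\eta_t\in K[F](t,Y_t,Z_t)\quad dt\otimes d\PP\text{-a.e.}
\end{equation}
Moreover, for some $\kappa_k\in\cK_k$, we have $\sup_t|Y_t^{\kappa_k}-Y_t|\to0$
a.s.\ and $Z^{\kappa_k}\to Z$ a.e.
\end{proposition}

\begin{proof}
\textbf{Step 1: Local estimates.} For rational $q\ge0$ define
\[
\tau_q=\inf\{t:\Lambda_t\ge q\}\wedge T,\qquad
\Lambda_t=\sup_{s\le t}R_s-R_0+\int_0^ta_sds,\qquad a=1+\alpha+\beta^2 .
\]
The process $\Lambda$ is continuous and increasing, and
$\Lambda_{\tau_q}=q\wedge\Lambda_T$. Almost surely $\tau_q=T$ for large $q$. On
$[0,\tau_q]$, $|Y^\kappa|$ is bounded by the constant $c_q=R_0+q$.

Fix an integer $j$. The constants $C_j$ below do not depend on $\kappa$ or $n$.
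On $[0,\tau_j]$ we have
\begin{equation}\label{etabound}
|\eta^\kappa|\le C_ja+\beta|Z^\kappa|,
\end{equation}
so $2|Y^\kappa||\eta^\kappa|\le C_ja+\frac12|Z^\kappa|^2$ there. It\^o's formula
for $|Y^\kappa|^2$ and a localization give
\begin{equation}\label{zbound}
\E\int_0^{\tau_j}|Z_t^\kappa|^2dt\le C_j .
\end{equation}
For $n\ge1$, split $[0,\tau_j]$ into the intervals
$I_l=[\tau_{(l-1)/n},\tau_{l/n}]$, $1\le l\le jn$. As $\int_{I_l}a_tdt\le1/n$,
the last two estimates and the Cauchy--Schwarz inequality yield
\begin{equation}\label{small}
\sum_{l=1}^{jn}\E\Big(\int_{I_l}|\eta_t^\kappa|dt\Big)^2\le\frac{C_j}n .
\end{equation}

\noindent\textbf{Step 2: Convergence at the times $\tau_q$.} Let $I$ be the set
of nonnegative rationals, $\cG_q=\cF_{\tau_q}$, and
\[
A_k=\{(Y^\kappa_{\tau_q})_{q\in I}:\kappa\in\cK_k\}\subset E_I .
\]
These sets are nonempty and decreasing. To see that they are stable, take
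$\kappa,\kappa'\in\cK_k$ and $A\in\cF_{\tau_q}$. Let $\kappa''_t=\kappa'_t$ on
$A^c\cap\{t>\tau_q\}$ and $\kappa''_t=\kappa_t$ elsewhere. Then
$\kappa''\in\cK_k$. On $[\tau_q,T]$ the pair
$1_A(Y^\kappa,Z^\kappa)+1_{A^c}(Y^{\kappa'},Z^{\kappa'})$ solves \eqref{approx}
for $\kappa''$. By uniqueness for Lipschitz BSDEs it equals
$(Y^{\kappa''},Z^{\kappa''})$ on that interval, which proves stability.

Theorem \ref{compact} gives $\kappa_k\in\cK_k$ such that $Y^{\kappa_k}_{\tau_q}$
converges in $L^2$ for every $q$. We write $(Y^k,Z^k,\eta^k)$ for the
corresponding processes.

\medskip\noindent\textbf{Step 3: Strong convergence.} Let $\bar Y=Y^k-Y^{k'}$ and
$\bar Z=Z^k-Z^{k'}$. By the It\^o isometry on each $I_l$, \eqref{approx} and
\eqref{small},
\[
\E\int_0^{\tau_j}|\bar Z_t|^2dt=\sum_l\E\Big|\int_{I_l}\bar Z_tdB_t\Big|^2
\le2\sum_l\E|\bar Y_{\tau_{l/n}}-\bar Y_{\tau_{(l-1)/n}}|^2+\frac{C_j}n .
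\]
Letting $k,k'\to\infty$ and then $n\to\infty$, we see that
$(Z^k1_{[0,\tau_j]})$ is Cauchy in $\mathcal H^2$. Next,
\[
\sup_{t\le\tau_j}|\bar Y_t|\le\max_{0\le l\le jn}|\bar Y_{\tau_{l/n}}|
+\max_l\int_{I_l}(|\eta^k_t|+|\eta^{k'}_t|)dt
+2\sup_{t\le\tau_j}\Big|\int_0^t\bar Z_sdB_s\Big| .
\]
By \eqref{small} and Doob's inequality, $(Y^k_{\cdot\wedge\tau_j})$ is Cauchy in
$\mathcal S^2$. Since $\tau_j=T$ eventually, the limits define $(Y,Z)$ on
$[0,T]$, with $Y_T=\xi$. Along a subsequence, the convergences hold in the sense
of the statement.

\medskip\noindent\textbf{Step 4: Identification of the limit.} By
\eqref{etabound} and \eqref{zbound}, $(\eta^k/a)$ is bounded in $L^2$ of the
finite measure $a1_{[0,\tau_j]}dt\,d\PP$ on $\cP$. A diagonal subsequence
converges weakly, for every $j$, to a process that we write $\eta/a$. Fix $j$. By
Mazur's lemma, suitable convex combinations of $(\eta^{k'})_{k'\ge k}$ converge
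to $\eta$ on $[0,\tau_j]$, both in $L^1(dt\otimes d\PP)$ and a.e. Thus
$dY=-\eta\,dt+Z\,dB$ on each $[0,\tau_j]$, which gives the equation in
\eqref{incl}.

Finally, fix $(t,\omega)$ at which these convergences hold, and let
$\varepsilon>0$. Since $\kappa_k\ge k$, for large $k$ the vector $\eta_t^k$ is an
average of values of $F(t,\cdot)$ on the ball of radius $\varepsilon$ around
$(Y_t,Z_t)$. The closed convex hull of the values on this ball therefore contains
$\eta_t$. As $\varepsilon$ is arbitrary, $\eta_t\in K[F](t,Y_t,Z_t)$.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{peano}
Let $p>1$ and $\xi\in L^p(\cF_T;\R^N)$. Let $F$ be measurable and satisfy
\eqref{lin} with $\beta$ constant and $\E(\int_0^T\alpha_tdt)^p<\infty$. Then
\eqref{incl} has a solution with $(Y,Z)\in\mathcal S^p\times\mathcal H^p$. In
particular, if $F$ is continuous in $(y,z)$, the BSDE
\[
Y_t=\xi+\int_t^TF(s,Y_s,Z_s)ds-\int_t^TZ_sdB_s
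\]
has a solution in $\mathcal S^p\times\mathcal H^p$.
\end{theorem}

\begin{proof}
Put $G'=|\xi|+\int_0^T(1+\alpha_t)dt$. The a priori estimate
\cite[Proposition 3.2]{BDHPS} uses only the growth of the generator, and gives
\[
\E\Big[\sup_t|Y_t^\kappa|^p+\Big(\int_0^T|Z_t^\kappa|^2dt\Big)^{p/2}\Big]
\le C\,\E[(G')^p],\qquad C=C(p,\beta,T).
\]
Applied on $[t,T]$ to $1_A(Y^\kappa,Z^\kappa)$, for all $A\in\cF_t$, it also gives
$|Y_t^\kappa|^p\le C\E[(G')^p|\cF_t]$. The right side is a continuous process, so
Proposition \ref{scheme} applies. The integrability of $(Y,Z)$ follows from
Fatou's lemma.
\end{proof}

By Remark \ref{compare}, the next theorem contains \cite[Theorem 4.2]{HM}.

\begin{theorem}\label{main}
Under (H1) and (H2), the game has a Nash equilibrium point.
\end{theorem}

\begin{proof}
Since $H^*\in K[H^*]$, (H2) implies
\begin{equation}\label{diag}
|H_i^*(t,z)|\le\alpha_t+\beta_t|z^i|,\qquad i=1,\dots,N .
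\end{equation}
Consider the scheme \eqref{approx} for $\xi=g$ and $F=H^*$, with $N\alpha$ in
place of $\alpha$ in \eqref{lin}. Fix $\kappa$ and $i$. By \eqref{diag},
$\eta^{\kappa,i}=\epsilon\,(1+\alpha+\beta|Z^{\kappa,i}|)$ for a process
$\epsilon$ with values in $[-1,1]$. Hence
\[
\eta^{\kappa,i}=\theta'\cdot Z^{\kappa,i}+\epsilon(1+\alpha),\qquad
\theta'=\epsilon\beta\frac{Z^{\kappa,i}}{|Z^{\kappa,i}|}1_{\{Z^{\kappa,i}\ne0\}}
\in\Theta .
\]
The process $\theta'$ is bounded, because $\epsilon=0$ where $\beta>\kappa$. So
$\zeta(\theta')$ has all moments and $\sup_t|Y_t^\kappa|$ is
$\PP^{\theta'}$-integrable. By Girsanov's theorem,
\begin{equation}\label{apriori}
|Y_t^{\kappa,i}|
=\Big|\E^{\theta'}\Big[g^i+\int_t^T\epsilon_s(1+\alpha_s)ds\Big|\cF_t\Big]\Big|
\le\E^{\theta'}[T+G|\cF_t].
\end{equation}
Lemma \ref{envelope} now shows that Proposition \ref{scheme} applies. Let
$(Y,Z,\eta)$ be the solution it provides.

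Let $\theta\in\Theta$, let $\tau$ be a stopping time, and put
$\theta''=\theta1_{[0,\tau]}+\theta'1_{(\tau,T]}\in\Theta$. By \eqref{apriori},
Jensen's inequality and (H1),
\[
\E^\theta|Y_\tau^{\kappa,i}|^p\le\E^{\theta''}(T+G)^p\le C ,
\]
with $C$ independent of $\theta,\tau,\kappa$. By Fatou's lemma $Y^i$ satisfies the
same bound.

So far we have used only (H1) and \eqref{diag}. By (H2), the control
$u_t=u^*(t,Z_t,\eta_t)$ satisfies $u_t\in\cN(t,Z_t)$ and $H(t,Z_t,u_t)=\eta_t$
a.e. It is a NEP by Proposition \ref{verif}(i).
\end{proof}

In the two corollaries below we assume (H1) and

\medskip\noindent\textbf{Assumption (H3).} The $U_i$ are compact, and $b$ and the
$h_i$ are continuous in $u$.

\medskip\noindent
Let $\cV(t,z)=\{H(t,z,u):u\in\cN(t,z)\}$ be the set of static equilibrium values.

\begin{corollary}\label{convex}
If every $\cV(t,z)$ is nonempty and convex, the game has a NEP. In particular,
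suppose that $b$ and the $h_i$ are sums of terms which each depend on the action
of only one player. Then there is a NEP in mixed controls. If moreover the $U_i$
are convex subsets of Euclidean spaces and these terms are affine, there is a NEP
in ordinary controls.
\end{corollary}

\begin{proof}
The function
\[
\Delta(t,z,u)=\sum_i\Big(H_i(t,z,u)-\min_{v\in U_i}H_i(t,z,[u^{-i}|v])\Big)\geq 0
\]
is measurable, continuous in $(z,u)$, and vanishes exactly on $\cN(t,z)$. Take a
measurable minimizer $\bar u(t,z)$ and put $H^*(t,z)=H(t,z,\bar u(t,z))$. The map
$z\mapsto\cV(t,z)$ is locally bounded with closed graph. So, as soon as its values
are nonempty,
\begin{equation}\label{hull}
K[H^*](t,z)\subset\conv\cV(t,z).
\end{equation}
If they are also convex, a measurable minimizer $u^*(t,z,\eta)$ of
$\Delta(t,z,u)+|H(t,z,u)-\eta|$ satisfies (H2). In the two particular cases,
$\cN(t,z)$ is a product of nonempty convex sets, on which $H$ is affine.
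\end{proof}

This gives non-Markovian counterparts of the results of \cite{BG,HMbang} on
separated and bang-bang games. Without convexity, we use a public signal, as
Nowak and Raghavan \cite{NR} did in discrete time. Let
$\lambda=(\lambda^0,\dots,\lambda^N)$ be a $\cP$-measurable process of probability
vectors. In the \emph{game with public signal $\lambda$}, player $i$ chooses one
mixed action $\nu^{i,l}$ for each value $l$ of the signal. His action space is
thus $\Pr(U_i)^{N+1}$, and $b,h_i$ are integrated against
$\sum_l\lambda_t^l\,\nu^{1,l}\otimes\dots\otimes\nu^{N,l}$.

\begin{corollary}\label{public}
Under (H1) and (H3) alone, there is $\lambda$ such that the game with public
signal $\lambda$ has a NEP.
\end{corollary}

\begin{proof}
Define $\cV$, $\Delta$ and $H^*$ as above for the game in mixed controls. A static
game with compact action sets and continuous costs has a mixed equilibrium
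\cite{Gli}, so \eqref{diag} and \eqref{hull} hold. The proof of Theorem
\ref{main} gives $(Y,Z,\eta)$ with $\eta_t\in\conv\cV(t,Z_t)$ a.e. Choose
$\lambda_t$ and mixed profiles $\nu_t^0,\dots,\nu_t^N$ measurably so as to
minimize
\[
\sum_l\Delta(t,Z_t,\nu^l)+\Big|\sum_l\lambda^lH(t,Z_t,\nu^l)-\eta_t\Big| .
\]
The minimum is zero a.e.\ by Carath\'eodory's theorem. Proposition \ref{verif}(i)
then applies to the game with public signal $\lambda$.
\end{proof}

\section{Games without a Nash equilibrium point}

One might hope that a measurable selection of static equilibria is enough for
Theorem \ref{main}, or that the signal in Corollary \ref{public} is unnecessary.
Both statements are false.

\begin{theorem}\label{counter}
Let $m=1$, $X=x_0+B$ and $g=0$, with $T>0$ and $x_0\in\R$ arbitrary. In each case
below there is a game with compact action sets and bounded coefficients $b(u)$,
$h_j(t,X_t,u)$, whose static games have a pure equilibrium which is a Borel
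function of $(t,x,z)$, and such that:
\begin{enumerate}
\item[(a)] $N=2$, the coefficients are continuous, and there is no NEP;
\item[(b)] $N=2$, the coefficients are Borel, and there is no NEP in ordinary or
mixed controls;
\item[(c)] $N=4$, the coefficients are continuous, and there is no NEP in ordinary
or mixed controls.
\end{enumerate}
\end{theorem}

The games (a) and (b) satisfy all the assumptions of \cite{HM} except the
continuity condition (A3)(ii). We force the continuation values to vanish, at a
point where no static equilibrium has value zero. This idea comes from the work
of Levy and McLennan \cite{LM} on stationary equilibria in discrete time, and the
oscillation in case (c) plays the role of their erratic perturbation. Here the
static games depend on $Z$ and not on $Y$. We use a rotation driven by $X$ to
recover information on $Y$ from $Z$.

\begin{proof}
Write $N=2k$.

\medskip\noindent\textbf{Step 1: An auxiliary minimization problem.} We choose a
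compact subset $Q$ of a Euclidean space, a function $\ell(t,w,s)$ on
$[0,T]\times\R^k\times Q$, and a continuous map $\gamma:Q\to\R^k$. We put
\[
\Gamma(t,w)=\{\gamma(s):s\text{ minimizes }\ell(t,w,\cdot)\text{ on }Q\}.
\]
We need $0\notin\Gamma(t,0)$. We also need a continuous function $L(t,y)$, smooth
for $y\ne0$, such that for $y\neq0$
\begin{gather}
\tfrac12|y|^2\le L\le C|y|^2,\qquad|\partial_tL|+|\nabla L|\le C|y|,\qquad
\mathrm{Id}\le D^2L\le C\,\mathrm{Id},\label{L1}\\
\partial_tL(t,y)+\nabla L(t,y)\cdot\varphi\ge-C|w-y|
\quad\text{for all }w\in\R^k,\ \varphi\in\Gamma(t,w).\label{L2}
\end{gather}

In case (a), take $Q=\{-1,1\}$ and $\ell=-sw$. In case (b), take $Q=[-1,1]$ and
$\ell=(s-\operatorname{sgn}w)^2$, with $\operatorname{sgn}0=1$. In both cases let
$\gamma(s)=s$ and $L=y^2$. Every $\varphi\in\Gamma(t,w)$ satisfies $|\varphi|=1$
and $\varphi w\ge0$, so all the requirements hold.

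In case (c) we have $k=2$. Choose $\psi\in C_c^\infty((\frac12,2))$ with
$\sum_{n\in\mathbf Z}\psi(2^nr)^2=1$ for $r>0$. For $t\in\R$ and $y\in\R^2$, set
\[
q(t,y)=\sqrt2\sum_{n\in\mathbf Z}\psi(2^n|y|)\sin(2^nt),\quad P=(q,q^2-1),\quad
\Psi(t,y)=-2\int_0^ty\cdot P(r,y)dr .
\]
At most two terms of the sum are nonzero, so $|q|\le2$. For $\frac12<|y|<4$, the
function $P$ is smooth and $8\pi$-periodic in $t$, with mean zero by orthogonality
of the sines. Hence $\Psi$ is smooth and periodic there. The identities
$P(2t,2y)=P(t,y)$ and $\Psi(2t,2y)=4\Psi(t,y)$ then give, for all $t$ and $y\ne0$,
\[
|\nabla P|\le C/|y|,\quad|\Psi|\le C|y|^2,\quad
|\partial_t\Psi|+|\nabla\Psi|\le C|y|,\quad|D^2\Psi|\le C .
\]
Let $Q=\{(s_0,\bar s)\in\R\times\R^2:|s_0|\le2,\ |\bar s|\le1\}$. For a large
constant $\lambda$, put
\begin{gather*}
\ell(t,w,s)=|w|\big(s_0-q(\lambda t,w)\big)^2-\bar s\cdot w,\qquad
\gamma(s)=(s_0,s_0^2-1)+\tfrac12\bar s,\\
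L(t,y)=|y|^2+\lambda^{-1}\Psi(\lambda t,y).
\end{gather*}
The function $\ell$ is continuous. Since $s_0^2+(s_0^2-1)^2\ge\frac34$, the map
$\gamma$ does not vanish. The bounds \eqref{L1} hold for large $\lambda$. For
$w\ne0$, the only element of $\Gamma(t,w)$ is
$\phi(t,w)=P(\lambda t,w)+w/(2|w|)$. For large $\lambda$,
\[
\partial_tL(t,y)+\nabla L(t,y)\cdot\phi(t,y)
=|y|+\lambda^{-1}\nabla\Psi(\lambda t,y)\cdot\phi(t,y)\ge0 .
\]
Moreover $|y||\varphi-\phi(t,y)|\le C|w-y|$ for $\varphi\in\Gamma(t,w)$. This
follows from the mean value theorem if $|w-y|\le|y|/2$, and from the boundedness
of $\gamma$ otherwise. This proves \eqref{L2}.

Note that in cases (b) and (c), $Q$ is convex and $\ell$ is convex in $s$.

\medskip\noindent\textbf{Step 2: The game and its static equilibria.} Each player
$j$ chooses $a_j\in[-1,1]$. In addition, player 1 chooses $s,s''\in Q$, and player
2 chooses $c\in[-1,1]$ and $s'\in Q$. We identify $v\in\R^{2k}$ with
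$(v_j+\ii v_{k+j})_{j\le k}\in\mathbf C^k$, and put
\[
\Xi(x,a,s)=-\ii a-e^{\ii x}\gamma(s),\qquad
\hat w=\im\big(e^{-\ii x}(c,a_2,\dots,a_N)\big)\in\R^k .
\]
The $j$-th real coordinate $\Xi_j$ does not depend on $a_j$. Define
$b=-\sum_ja_j$ and
\begin{align*}
h_1&=\tfrac12a_1^2+\Xi_1(x,a,s')+\ell(t,\hat w,s)-\ell(t,\hat w,s')+|s''-s'|^2,\\
h_2&=\tfrac12a_2^2+\Xi_2(x,a,s'')+(c-a_1)^2+|s'-s|^2-|s''-s|^2,\\
h_j&=\tfrac12a_j^2+\Xi_j(x,a,s')\qquad(j\ge3).
\end{align*}
In all cases $h_j$ is continuous in the action of player $j$.

Consider a static equilibrium at $(t,x,z)$, pure in case (a) and possibly mixed in
cases (b) and (c). Each $H_j$ is a sum of terms involving at most one of the
variables of player $j$. So the law of each variable is carried by the minimizers
of its own expected term. We obtain in turn the following facts.
\begin{itemize}
\item $a_j$ is the projection $\Pi z^j$ of $z^j$ on $[-1,1]$, and $c=a_1$. Thus
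$\hat w=w:=\im(e^{-\ii x}\Pi z)$.
\item The law of $s$ is carried by the minimizers of $\ell(t,w,\cdot)$.
\item $s'$ is the mean of $s$, which is also such a minimizer, and $s''=s'$.
\end{itemize}
Conversely, these values of $a$ and $c$, with $s=s'=s''$ a Borel minimizer, form
a pure equilibrium. At every equilibrium, the terms that follow $\Xi_j$ in $h_j$
have total mean zero. Using $|\Pi z|\le|z|$ and $|z-\Pi z|\le|z|^2$, we find that
the vector of equilibrium values is
\begin{equation}\label{value}
H=-\ii z-e^{\ii x}\varphi+r,\qquad
\varphi=\gamma(s')\in\Gamma(t,w),\qquad|r|\le C|z|^2 .
\end{equation}

\noindent\textbf{Step 3: Rotation of the continuation values.} Suppose that $u$ is
a NEP, and let $(Y,Z)\in\mathcal S^2\times\mathcal H^2$ solve the linear BSDE
\eqref{linear}. Since $Y^j_t=\E^u[\int_t^Th_jds|\cF_t]$, we have
$|Y_t|\le C(T-t)$. By Proposition \ref{verif}(ii), \eqref{value} holds a.e.\ along
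$(t,X_t,Z_t)$, with processes $w_t,\varphi_t,r_t$.

Set $W=e^{-\ii X}Y$. In It\^o's formula, the covariation of $e^{-\ii X}$ and $Y$
cancels the contribution of the term $-\ii z$ in \eqref{value}. We get
\[
dW_t=(\varphi_t-\tfrac12W_t+\rho_t)dt+V_tdB_t,\qquad W_T=0,
\]
where $V=e^{-\ii X}Z-\ii W$ and $\rho=-e^{-\ii X}r$, so that $|\rho|\le C|Z|^2$.
Write $W=y+\ii D$ and $V=V'+\ii V''$, with $y,D,V',V''$ in $\R^k$. Then
\begin{equation}\label{read}
w_t=y_t+V''_t\qquad\text{whenever }|Z_t|\le1 .
\end{equation}

\noindent\textbf{Step 4: The values vanish near $T$.} Let $0<\delta\le1\wedge T$.
From now on $t\in[T-\delta,T]$, $\E_t=\E[\,\cdot\,|\cF_t]$, and $C$ does not depend
on $\delta$. Put
\[
n=\sup_t\Big\|\E_t\int_t^T|Z_s|^2ds\Big\|_\infty,\qquad M=\sup_t\|y_t\|^2_\infty .
\]
We have $|Y|\le C\delta$ and $|H|\le C(1+|Z|)$. So $M<\infty$, and It\^o's formula
for $|Y|^2$ gives $n\le C\delta^2$. Also
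\[
\E_t\Big(\int_t^T|Z_s|^2ds\Big)^2
=2\E_t\int_t^T|Z_s|^2\,\E_s\Big[\int_s^T|Z_v|^2dv\Big]ds\le2n^2 .
\]
Since $\varphi$ is real,
$D_t+\int_t^Te^{(s-t)/2}V''_sdB_s=-\int_t^Te^{(s-t)/2}\im\rho_s\,ds$. Squaring and
conditioning, we obtain
\begin{equation}\label{Dest}
|D_t|^2+\E_t\int_t^T|V''_s|^2ds\le Cn^2 .
\end{equation}

It\^o's formula holds for $L(t,y_t)$, with the derivatives of $L$ set to zero at
$y=0$. To see this, apply it to $L(t,y)(1-\chi(y/\varepsilon))$, with $\chi$ a
smooth cutoff equal to $1$ near $0$, and let $\varepsilon\to0$ using \eqref{L1}
and dominated convergence. By the occupation times formula, $V'=0$ a.e.\ on
$\{y=0\}$. Next,
\[
\partial_tL(t,y_t)+\nabla L(t,y_t)\cdot\varphi_t\ge-C|V''_t|-C|y_t||Z_t|^2 .
\]
This follows from \eqref{L2} and \eqref{read} when $|Z_t|\le1$, and from
\eqref{L1} when $|Z_t|>1$. As $L(T,y_T)=0$, we deduce from \eqref{L1} and
\eqref{Dest} that
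\[
|y_t|^2+\E_t\int_t^T|V'_s|^2ds
\le C\,\E_t\int_t^T\big(|V''_s|+|y_s||Z_s|^2+|y_s|^2\big)ds
\le C\sqrt\delta\,n+C\delta M .
\]
For small $\delta$ this gives first $M\le C\sqrt\delta\,n$, and then
$\E_t\int_t^T|V'_s|^2ds\le C\sqrt\delta\,n$. Since $|Z|\le|V|+|W|$, these bounds
and \eqref{Dest} yield
\[
n\le C\sqrt\delta\,n+Cn^2\le C\sqrt\delta\,n .
\]
Hence $n=0$ for small $\delta$, and then $Y=0$ and $Z=0$ on $[T-\delta,T]$. The
drift of $Y$ must vanish a.e.\ on this interval. By \eqref{value} it equals
$e^{\ii X_t}\varphi_t$ with $\varphi_t\in\Gamma(t,0)$, and $0\notin\Gamma(t,0)$.
This is a contradiction.
\end{proof}

\begin{remark}
We do not know whether (H1) and (H3) imply the existence of a NEP in mixed
controls when $N=2$ or $N=3$. Our existence results assert neither uniqueness nor
a Markovian form of the equilibrium, and they do not cover the quadratic
generators of \cite{Wang}.
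\end{remark}

\end{document}
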